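# A scattering theory construction of receding black holes with regular event horizons

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct asymptotically flat solutions of the Einstein vacuum equations in $3+1$ dimensions that settle down, towards future timelike infinity, to any number of Schwarzschild black holes with arbitrary masses, distinct velocities and arbitrary impact parameters. The solutions have any prescribed finite regularity across the future event horizons. This proves a conjecture of Kadar, in the stronger form that excludes weak null singularities. We overcome the blueshift by using analyticity in time to build approximate solutions whose error decays at an arbitrarily large exponential rate.

## 1 Introduction

The Einstein vacuum equations
$$\operatorname{Ric}(G)=0 \tag{1.1}$$
have the Schwarzschild black hole as an explicit solution, and a Lorentz boost sets it in uniform motion. The final state conjecture predicts that generic asymptotically flat solutions settle down to finitely many black holes moving apart. Kadar [K1, §1.1.1] conjectured that solutions with $n$ outgoing black holes exist near future timelike infinity $i^+$. He pointed out that the direct backward construction should produce weak null singularities on the event horizons, and asked for solutions without them. We construct such solutions.

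**Theorem 1.1** (Rough form of Theorem 1.2). *Given finitely many masses, distinct velocities and an integer $m$, there is an asymptotically flat $C^m$ solution of (1.1) that converges as $t\to+\infty$ to the corresponding receding Schwarzschild black holes. The solution extends across all future event horizons, and the convergence holds there too.*

**Overview of the introduction.** Section 1.1 reviews earlier work, Section 1.2 states the theorem, and Section 1.3 describes the proof.

### 1.1 Previous works and motivation

**General relativity.** Dafermos, Holzegel and Rodnianski [DHR] constructed spacetimes settling down to one Kerr black hole by solving backwards from scattering data. In that direction the horizon redshift becomes a blueshift, so the data must decay at a sufficiently large exponential rate. Generic polynomially decaying data are expected to give weak null singularities, like those in [L]. Several black holes interact at a polynomial rate, so this obstruction cannot be ignored. Angelopoulos and Kadar [AK] study the resulting matching problem for scalar waves on extremal Reissner–Nordström.

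Initial data with many black holes are known, as is some information on their evolution [CCI, CM, SW]. The closest results on spacetimes are due to Hintz. He glued several black holes into de Sitter space [H1], where they eventually lose causal contact. He also glued a small Kerr black hole along a timelike geodesic, on compact subsets of a given spacetime [H2]. To my knowledge, no asymptotically flat vacuum solution with several black holes and regular event horizons has been constructed up to $i^+$.

**Dispersive equations.** Martel and Merle [MM] constructed multi-solitons for the energy critical wave equation in dimension five. Kadar proposed the three-dimensional equation, whose soliton has a $1/r$ tail, as a model for (1.1). He constructed solutions with one soliton in [K1] and with several in [K2]. The model has no horizon, gauge freedom or quasilinear terms.

### 1.2 Main theorem

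Let $X=(t,x)$ be inertial coordinates on Minkowski space $(\mathbb R^{1+3},\eta)$. Fix $n$ distinct future timelike half-lines from the origin. Let $(\tau_a,y_a)$ be inertial coordinates with the same origin in which line $a$ is $\{y_a=0\}$, and put $r_a=|y_a|$, $r=\min_a r_a$. Let $g_a=\eta+k_a$ be the Schwarzschild metric of mass $M_a>0$, with $(\tau_a,y_a)$ as the ingoing wave coordinates of Section 2.1. Its future event horizon is $\{r_a=M_a\}$.

**Theorem 1.2.** *Let $m\ge2$ and $\mathbf b_1,\dots,\mathbf b_n\in\mathbb R^3$. There are $T>0$, radii $r_{0,a}\in(0,M_a)$ and a $C^m$ solution $G$ of (1.1) on*
$$\mathcal M=\{t\ge T\}\cap\bigcap_a\{r_a\ge r_{0,a}\}$$
*with the following property. There are coordinates $\mathsf x=\Phi(X)$ in which the components $g$ of $G$ satisfy*
$$\Big|\partial_X^\alpha\Big(g-\eta-\sum_ak_a(X)\Big)\Big|\lesssim|X|^{-1}r^{-1/2-|\alpha|},\qquad|\alpha|\le m. \tag{1.2}$$
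*Here $\partial\Phi\to1$ as $|X|\to\infty$, and $\Phi$ is the identity outside disjoint timelike cones around the lines. In a smaller cone around line $a$,*
$$\Phi=\big(\tau_a,\ \xi_a(\tau_a)+\mathsf A_a(\tau_a)y_a\big),\qquad\mathsf A_a=1+O(\tau^{-1}),\qquad\xi_a=\mathbf c_a\log\tau+\mathbf b_a+O(\tau^{-1/8}) \tag{1.3}$$
*for some $\mathbf c_a\in\mathbb R^3$.*

**Remark 1.3** (Event horizons). Fix $\kappa<1$ larger than all the speeds, and let $\delta>0$. At late times $r_a$ decreases along future causal curves in $\{r_a\le M_a-\delta\}$, and the coordinate spheres there are trapped. A late point with $r_a\ge M_a+\delta$ for all $a$ can reach $\{|x|\ge\kappa t\}$: move slowly outwards until the metric is nearly flat, then follow a straight line. So the event horizon lies in $\{r_a=M_a+o(1)\}$, in the interior of $\mathcal M$, where $G$ is $C^m$.

**Remark 1.4** (Infinity). The slice $\{t=T\}$ is asymptotically flat, with $n$ trapped boundary spheres. Its ADM four-momentum is the sum of those of the $g_a$. The solution covers all retarded times. Near the light cone $\partial g=O(|X|^{-2})$, so there is no outgoing radiation.

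**Remark 1.5** (Time orientation). For black holes arriving from $i^-$ one solves forwards, and the redshift helps. Reversing time in such a problem would give regular *past* horizons only. The regularity of the future horizons needs a different mechanism, given in Section 6.

**Remark 1.6** (What is not proved). The solution depends on $m$, and we do not claim that it is $C^\infty$. We claim neither uniqueness nor stability, and the final spins are zero.

### 1.3 Idea of the proof and outline

A backward energy estimate closes if the error is $O(e^{-At})$ near the black holes with $A$ large. We reach this accuracy in two stages.

*From polynomial to exponential decay.* Following [H2, K1, K2], we alternate between a stationary problem near each black hole and the flat wave equation. We keep track of analyticity along the scaling vector field, and find that the $j$-th correction has size $(Cj/t)^{j/8}$. Truncating at $j\sim t$ leaves an error $e^{-ct}$ with $c$ small.

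*From a small rate to a large rate.* For a function holomorphic in a sector, time frequencies above $\Omega$ contribute $O(e^{-c\Omega t})$. It therefore suffices to solve the equation at bounded complex frequencies, with solutions that are regular at the future horizon and incoming at infinity. The obstructions are the total transmission modes. They are discrete for linearised gravity, so we can avoid them. They do not exist for the scalar equation that governs the gauge condition, so that condition is recovered to the same accuracy.

Several tools are borrowed. Nagumo-type norms, optimal truncation, exterior complex scaling and Pólya peaks are classical. Complex contours around a horizon appear in [GCL]. The argument for Lemma 6.1(a) is in the spirit of the monodromy computations in [MvdB, MN].

**Overview.** Section 2 fixes notation and the ansatz. Sections 3 and 4 contain the linear theory at low frequency. Sections 5 and 6 carry out the two stages, and Section 7 produces the exact solution.

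## 2 Geometric set up and notation

Fix $q=m+20$. The constants $c,\vartheta$ may decrease, and $T$ may increase, finitely many times. Near a single line we drop the index $a$.

### 2.1 Wave coordinates

For a metric with components $g$ in coordinates $\mathsf x$, put $\Upsilon_\lambda=g_{\lambda\nu}\Box_g\mathsf x^\nu$ and
$$\mathcal R(g):=-2\operatorname{Ric}(g)-2\partial_{(\mu}\Upsilon_{\nu)}=g^{\alpha\beta}\partial_\alpha\partial_\beta g+Q(g)(\partial g,\partial g). \tag{2.1}$$
Both are covariant under affine changes of $\mathsf x$. The trace reversal of $\partial_{(\mu}\Upsilon_{\nu)}$ is the sum over $\lambda$ of the bilinear energy momentum tensors of the scalars $\Upsilon_\lambda$ and $\mathsf x^\lambda$. The Bianchi identity therefore gives
$$\Box_g\Upsilon_\lambda+(\Box_g\mathsf x^\nu)\,\partial_\lambda\Upsilon_\nu=-\nabla^\mu\big(\mathcal R_{\mu\lambda}-\tfrac12g_{\mu\lambda}\operatorname{tr}\mathcal R\big), \tag{2.2}$$
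where $\Box_g$ is the *scalar* wave operator.

Let $(\mathsf v,\mathfrak r,\mathbf n)\in\mathbb R\times\mathbb R_+\times S^2$ be ingoing coordinates for the Kerr metric with mass $M'$, specific angular momentum $\mathbf a$ and inner horizon radius $\mathfrak r_-$. By [CS],
$$\tau=\mathsf v-\mathfrak r-2M'\log(\mathfrak r-\mathfrak r_-),\qquad y=(\mathfrak r-M')\mathbf n+\mathbf a\times\mathbf n$$
are wave coordinates. Write $g_\mu(y)$ for the components in these coordinates, where $\mu=(M'-M,\mathbf a)$ is small. They are analytic in $(\mu,1/r,y/r)$, and $g_\mu-\eta=O(1/r)$. For $\mu=0$ we have $\mathfrak r=r+M$ and $g^{rr}=(r-M)/(r+M)$, and $d\tau$ is timelike for $r>0$.

Let $P_a$ be the linearisation of $\mathcal R$ at $g_a$, and let $\Box_a=\Box_{g_a}$. They differ by $O(r^{-2})\partial+O(r^{-3})$. Replacing $\partial_\tau$ by $-z$ gives operators $P_a(z)$ and $\Box_a(z)$ in $y$.

### 2.2 Foliation and scaling

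Choose a smooth function $s\sim|X|$ on $\{t\ge0\}\setminus\{0\}$, homogeneous of degree one, with $ds$ timelike and $s$ increasing to the future. We require $s=\tau_a$ on disjoint cones $\{r_a\le10c_0\tau_a\}$, with $c_0$ small. A smoothing of $\max(\min_a\tau_a,\ \epsilon(t+|x|/2))$ will do. We work on $\{t\ge0\}$ with $s$ large. A *slice* is a level set of $s$.

We need a scaling vector field equal to $\tau\partial_\tau$ near the horizons. Put $R=3\max M_a$, $p=q+10$ and
$$\tilde r(r)=(r-R)\exp\big(-(r-R)^{-p}\big),\qquad r>R,$$
with inverse $r(\tilde r)$. Let $\chi$ be a cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

Take a second copy of Minkowski space, with coordinates $\tilde X$ and radii $\tilde r_a$. Identify the complement of its lines with $\{r>R\}$ by keeping $\tau_a$ and the angles, and setting
$$r_a=\tilde r_a+\chi\big(\tilde r_a/4c_0\tau_a\big)\big(r(\tilde r_a)-\tilde r_a\big).$$
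Outside the cones $X=\tilde X$. On the *cores* $\{r_a\le R\}$ set $\tilde r_a=0$. Define
$$S=\tilde X\cdot\partial_{\tilde X},\qquad\sigma=\big(-\eta(\tilde X,\tilde X)\big)_+^{1/2}.$$
Then $Ss=s$ and $S\sigma=\sigma$. For $\tilde r\le4c_0\tau$,
$$S=\tau\partial_\tau+\beta\partial_r,\qquad\beta=\frac{(r-R)_+^{p+1}}{(r-R)_+^p+p},$$
so $S$ extends as a $C^p$ vector field to the cores. The cutoffs
$$\chi_a=\chi(\tilde r_a/c_0\tau_a),\qquad\chi_{a,j}=\chi(2j\tilde r_a/c_0\tau_a)\quad(j\ge1)$$
are invariant under $S$.

The function $\beta$ is holomorphic and $O(|r-R|)$ in a sector with vertex $R$. Hence the flow $e^{wS}$ extends holomorphically to small complex $w$, with symbol bounds for $p$ derivatives in $X$.

### 2.3 A contour around the horizon

Let $\psi\ge0$ be a small even bump function, positive exactly on $(-1,1)$. Let $\Gamma$ be the curve
$$r=M\cosh(\kappa+i\psi(\kappa)),\qquad\kappa\in\mathbb R.$$
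It comes from $+\infty$ along the real axis, encloses a lens $\mathbb D\ni M$ contained in $\{|r|<2M\}$, and returns along the real axis. Fix a real $r_0\in\mathbb D$ with $r_0<M$.

Until Section 7, the radius near each line ranges over $\Gamma$. **All functions take the same values on the two real branches of $\Gamma$ and extend holomorphically in $r$ to $\mathbb D$.** This is a closed condition, preserved by products and derivatives. By the maximum principle, bounds on $\Gamma$ imply bounds for real $r\ge r_0$. In weights, $r$ means $|r|$.

We write $\mathcal C^l$ for the Hölder space $C^{l,1/2}$ of such functions on a slice, with norm taken uniformly over unit balls.

The flow of $S$ identifies the slices, so a function on spacetime is a map from $s$ to a fixed space $\mathcal C^l$. We call it *holomorphic in a sector* if this map extends holomorphically to $\{|\arg s|\le\vartheta,\ |s|\ge T\}$. Its norm at $s$ is computed on the real slice $|s|$. The norms on the slices $s$ and $s'$ are equivalent up to a factor $C(s/s'+s'/s)^C$.

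Our equations continue holomorphically in this sense. At $\arg s=\varphi$, the contour $\Gamma$ is replaced by its image $\Gamma_\varphi$ under $\tilde r\mapsto e^{i\varphi}\tilde r$. All constructions respect complex conjugation, so they give real metrics at real points.

### 2.4 The ansatz

The unknown $U$ consists of a symmetric matrix function $u(X)$ and, for each line, functions $C(\tau)$ (a symmetric matrix), $\xi(\tau)\in\mathbb R^3$ and $\mu(\tau)\in\mathbb R^4$. Let $\bar k_a(\tau)$ be the value of $\sum_{b\ne a}k_b$ on line $a$. Put
$$v=\xi',\qquad\nu=(v',\mu')\in\mathbb R^7,\qquad\pi=(v,\mu,C+\bar k).$$

Apply the Gram–Schmidt process to $(1,v),e_1,e_2,e_3$ with respect to $\eta+C+\bar k$, and let $E(\pi)$ have the resulting columns. Let $\mathsf A^{-1}$ be the spatial block of $E^{-1}$, and put $\mathbf k=E^{-T}(g_\mu-\eta)E^{-1}$. Define
$$\Phi=X+\sum_a\chi_a\cdot\big(0,\ \xi_a+(\mathsf A_a-1)y_a\big),\qquad g=\eta+\sum_ak_a+u+\sum_a\chi_a(\mathbf k_a-k_a). \tag{2.3}$$
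Let $G=g_{\alpha\beta}\,d\Phi^\alpha d\Phi^\beta$. Let $\mathcal F(U)$ be $\mathcal R(g)$, computed in the coordinates $\mathsf x=\Phi$ and regarded as a function of $X$.

Where $\chi_a=1$, we have $g=\eta+\mathbf k+H$ with $H=u+\sum_{b\ne a}k_b$, and
$$\partial_{\mathsf x^0}=\partial_\tau-\mathsf A^{-1}(v+\mathsf A'y)\cdot\partial_y,\qquad(\partial_{\mathsf x^i})_i=\mathsf A^{-T}\partial_y.$$
Put $\mathring H=H-C-\bar k$. If $\pi$ is constant and $\mathring H=0$, then $g$ is an affine image of $g_\mu$, so $\mathcal R$ and $\Upsilon$ vanish. Hence, in general, the terms of $\mathcal F$ in which no derivative falls on $H$ add up to
$$O(r^{-3})\mathring H+O(r^{-2})\pi'+O(r^{-1})(\pi'',\pi'\otimes\pi'), \tag{2.4}$$
with coefficients analytic in $(\pi,\mathring H,1/r,y/r)$. Let $\mathsf F_a(y)=O(r^{-2})$ be the coefficient of $\nu$ in the middle term at $\pi=\mathring H=0$.

## 3 Spectral properties of Schwarzschild at zero frequency

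Let $\mathcal X^l_\gamma$ be the space of functions of $y$ whose $\mathcal C^l$ norm at scale $r$ is $O(r^\gamma)$. We quote two results for the Schwarzschild metric $g_0$.

* **No hair** [HHV, Theorem 8.1]. Let $h$ be a stationary solution of the linearised vacuum equations with finitely many spherical harmonics. Suppose it is smooth across the future horizon, and $O(r^{-1/2})$ together with all $r\partial$ derivatives. Then $h$ is a linearised Kerr metric plus $\mathcal L_Vg_0$, with $V$ smooth and stationary.
* **Charges** [IW]. For a linearised solution $h$ and a vector field $V$, the symplectic current of $h$ and $\mathcal L_Vg_0$ equals $d\mathbf Q_V[h]$, for a two-form built locally from $g_0,h,V$. If $V$ is Killing, this form is closed. For linearised Kerr metrics its integrals over spheres give the variations of mass and angular momentum.

**Lemma 3.1.** *The map $(w,\nu)\mapsto P(0)w+\nu\cdot\mathsf F$ from $\mathcal X^{q+2}_{1/2}\times\mathbb C^7$ to $\mathcal X^q_{-3/2}$ is onto and has finite-dimensional kernel.*

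*Proof.* *Step 1: index.* We have
$$\Box_a(0)=\mathfrak r^{-2}\big(\partial_r(r^2-M^2)\partial_r+\Delta_{S^2}\big).$$
On $\Gamma\times S^2$ its principal part is $\mathfrak r^{-2}((1+i\psi')^{-2}\partial_\kappa^2+\Delta_{S^2})$, which is elliptic. At infinity it tends to $\Delta$. For $\gamma=\pm\frac12$, the Schauder estimates and the weighted estimates for $\Delta$ show that $\Box_a(0)$ and $P(0)$ map $\mathcal X_\gamma^{q+2}\to\mathcal X^q_{\gamma-2}$ with closed range and finite-dimensional kernel. Their difference is compact.

Take $\gamma=-\frac12$. On each spherical harmonic, the only solution of $\Box_a(0)w=0$ that is regular at $M$ is a Legendre polynomial, which does not decay. So $\Box_a(0)$ is injective and bounded below.

For a source with one harmonic, solve by a power series at $M$ and subtract a multiple of the Legendre polynomial to obtain decay. Approximating a general source by bounded finite sums gives surjectivity. Thus $P(0)$ has index zero for $\gamma=-\frac12$.

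*Step 2: the cokernel has dimension at most seven.* Let $h\in\mathcal X^{q+2}_{-1/2}$ solve $P(0)h=0$. It has finitely many harmonics, because the kernel is finite-dimensional and rotation invariant. By (2.2) and Step 1, its linearised $\Upsilon$ vanishes. So $h$ solves the linearised vacuum equations, and $h=\dot\mu\cdot\partial_\mu g_\mu+\mathcal L_Vg_0$ with $V$ stationary.

The gauge condition says $\Box_aV^\lambda=0$. So the components of $V$ are finite sums of Legendre polynomials times harmonics. As $\mathcal L_Vg_0$ decays, $V$ is a translation plus a rotation. Rotations and $\partial_\tau$ are Killing. Hence the kernel, and therefore the cokernel, has dimension at most $4+3$.

Solving Laplace's equation for large $r$ shows that $\mathcal X^q_{-3/2}=P(0)\mathcal X^{q+2}_{1/2}+\mathcal X^q_{-5/2}$. So the cokernel for $\gamma=\frac12$ also has dimension at most seven.

*Step 3: modulation fills the cokernel.* It remains to show that $P(0)w+\nu\cdot\mathsf F=0$ forces $\nu=0$. We may assume that $\nu=(\dot v,\dot\mu)$ is real.

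Linearise (2.3) for one black hole without cutoff, in the direction $u=w$, $C=0$, $\xi=\tau^2\dot v/2$, $\mu=\tau\dot\mu$. In the coordinates $\mathsf x$ this gives a solution of $P\dot g=0$, namely $\dot g=h-\mathcal L_Zg_0$, where
$$h=w+\tau\dot\mu\cdot\partial_\mu g_\mu+(\dot v\cdot y)\big(d\tau\otimes\partial_\tau^\flat+\partial_\tau^\flat\otimes d\tau\big),\qquad Z=(\tau\,\dot v\cdot y,\ \tau^2\dot v/2).$$
The components of $\partial_\tau Z$ solve the wave equation, so the linearised $\Upsilon$ of $\dot g$ is stationary. It is $O(r^{-1/2})$, because $\dot g=w$ and $\partial_\tau\dot g=O(1/r)$ at $\tau=0$. It therefore vanishes, and $h$ solves the linearised vacuum equations.

The Killing charges of $h$ do not depend on $\tau$. So those of $\partial_\tau h=\dot\mu\cdot\partial_\mu g_\mu$ vanish, and $\dot\mu=0$.

Now $h$ and $V=\dot v\cdot\partial_y$ are stationary. By Stokes' theorem, the symplectic flux of $h$ and $\mathcal L_Vg_0$ through $[0,1]_\tau\times\{r=\text{const}\}$ is zero. As $r\to\infty$, this flux equals, up to $O(r^{-1/2})$, the Minkowski flux of
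$$h_1=-2(\dot v\cdot y)\,d\tau^2,\qquad h_2=V(2M/r)\,(d\tau^2+dy^2).$$
Their linearised Einstein tensors on Minkowski space are $0$ and $8\pi M(V\delta_0)\,d\tau^2$. By Green's identity the flux is a nonzero constant times $M|\dot v|^2$. So $\dot v=0$. ∎

## 4 Linear theory

### 4.1 Graded spaces

Put $\delta=\frac18$ and $e=s^{-2+\delta}$. For a *grade* $j\ge0$ put
$$L=\frac{s}{\max(j,1)},\qquad\ell=\min(r,L).$$
Functions of grade $j$ live on $\{L\ge K\}$, where $K$ is large. Let $\|f\|_{j,\omega}$ be the supremum over this set of $s^{\delta j}\omega^{-1}$ times the rescaled $\mathcal C^q$ norm of $f$ on the ball of radius $c_0\ell$ in the slice.

Choose a smooth $\rho$, homogeneous of degree one, with $0\le\rho\le s$. Let it vanish on the cones of Section 2.2 and equal $s$ outside a cone $\{|x|\le\kappa t\}$, $\kappa<1$. Put
$$\mathcal D_{i,\alpha}=\rho^{|\alpha|}\partial^\alpha S^i,\qquad o=i+|\alpha|,\qquad(N)_o=N(N+1)\cdots(N+o-1).$$
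For small $\theta,\varepsilon>0$ define
$$[f]_{j,\omega,N}=\sup_{i,\alpha}\frac{\theta^o\varepsilon^{|\alpha|}}{(N)_o}\|\mathcal D_{i,\alpha}f\|_{j,\omega}\quad(j\ge1),\qquad[f]_{0,\omega}=\sum_o\frac{\theta^o}{o!}\max_{i+|\alpha|=o}\varepsilon^{|\alpha|}\|\mathcal D_{i,\alpha}f\|_{0,\omega}.$$
We use three properties of these norms.

1. *Under products, grades and indices $N$ add,* with grade zero counting as index zero. This follows from the Leibniz rule, the identity $\sum_i\binom oi(N)_i(N')_{o-i}=(N+N')_o$, and the inequality $\binom oi(N)_{o-i}\le(N)_o/i!$.
2. *If $N\sim j$, one more derivative $S$ or $\rho\partial$ costs a factor $O(j)$ and raises $N$ by one.* Indeed $(N)_{o+1}=N(N+1)_o$. A factor $1+o/j$ is absorbed in the same way.
3. *The fixed coefficients in Section 2 have finite grade zero norms,* with their natural weights, if $\theta$ is small. This is Cauchy's estimate for $e^{wS}$ and, on $\operatorname{supp}\rho$, for translations. Likewise $S^i\partial=\sum_l\binom ilc_l\,\partial S^{i-l}$ with $c_l=O(C^ll!)$. So $S^i$ may be commuted with $\partial$, or replaced by $(S+2)^i$, at the cost of a constant.

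In the rest of this section $j\ge1$ and $j\le N\lesssim j$. We write $f\preceq\omega$ if $[f]_{j,\omega,N+d}\lesssim1$, uniformly in $j$. Here $d$ depends only on $q$, and may increase finitely many times.

### 4.2 The far zone

**Lemma 4.1.** *In this lemma, use the coordinates $\tilde X$ and put $\ell=\min(\tilde r,L)$. Let $\varepsilon$ be small. If $F\preceq eL^{-3/2}$, then the advanced solution of $\Box u=F$ satisfies*
$$u\preceq eL^{1/2},\qquad\partial u\preceq eL^{-1/2},\qquad\partial^2u\preceq eL^{-1/2}\ell^{-1}.$$

*Proof.* *Step 1: size.* The function $s$ increases at a uniform rate along future null rays. Hence
$$\int s^{-\gamma}(t+|y|,x+y)\,\frac{dy}{|y|}\lesssim(s/\gamma)^2s^{-\gamma},\qquad\gamma\ge3. \tag{4.1}$$
Apply this to $S^iu=\Box^{-1}(S+2)^iF$ with $\gamma=\frac72+\delta(j-1)\sim j$. This gives the required pointwise bound for every $S^iu$.

*Step 2: $\alpha=0$ in a timelike cone.* Where $S$ is uniformly timelike,
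$$\Box=\Delta_s+O(s^{-1})\partial S+O(s^{-1})\partial. \tag{4.2}$$
Here $\Delta_s$ is elliptic on the slices, and all coefficients are homogeneous and smooth across the lines. Each $\partial$ is a combination of tangential derivatives $\nabla$ and $s^{-1}S$. Thus $L^2\Delta_su$ equals $L^2F$ plus terms in $(L\nabla)(S/j)u$, $(S/j)^2u$ and lower order terms.

Apply interior $L^4$ estimates on balls of radius $\sim L$, first in divergence form and then in nondivergence form. They bound $u$ in the rescaled spaces $W^{1,4}$ and $W^{2,4}\subset C^1$. This gives the pointwise bound for $\partial u$.

Next apply Schauder estimates on balls of radius $\sim\ell$ to $u$ minus its value at the centre. They give the remaining bounds, one derivative at a time. Each step uses at most two more powers of $S/j$, and applies equally to $S^iu$.

*Step 3: $\alpha\ne0$ in a timelike cone.* On $\operatorname{supp}\rho$ we have $\ell\sim L$. Let $\rho_1=\chi'\rho$, where $\chi'$ is a homogeneous cutoff supported in a timelike cone and equal to one near the closure of $\{\rho\ne s\}$.

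Let $b_{i,l}$ be the largest of the norms
$$\|L^\kappa\rho_1^l\partial^\kappa\partial^\alpha S^iu\|_{j,eL^{1/2}},\qquad|\alpha|=l,\quad\kappa\le2,$$
taken on $\operatorname{supp}\rho_1$. Let $f_{i,l}$ be the corresponding norm of $L^2\rho_1^l\partial^\alpha(S+2)^iF$. We claim that for $l\ge1$
$$b_{i,l}\lesssim f_{i,l}+b_{i+1,l-1}+(l+j)b_{i,l-1}+l\,b_{i+1,l-2}+(l+j)^2b_{i,l-2}, \tag{4.3}$$
where terms with a negative index are omitted.

To see this, apply the Schauder estimate for $\Delta_s$ at scale $L$ to $\rho_1^l\partial^\alpha S^iu$. In the terms coming from (4.2), move $S$ onto $S^i$ and use $\rho_1/s\le1$; this lowers $l$ by one. In the undifferentiated term use $\rho_1/L\le j$. Each derivative falling on $\rho_1^l$ lowers $l$ by one and costs a factor $l$. These are the terms in (4.3).

The constant in (4.3) does not depend on $\theta$ or $\varepsilon$. The factor $(\chi')^l$ in $f_{i,l}$ costs $(1+l/j)^{q+1}$, which property 2 absorbs. Insert the bound
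$$b_{i,l}\le C_*\,\varepsilon^{-l}\theta^{-i-l}(N+d)_{i+l}$$
for smaller $l$ into (4.3). The last four terms return $O(\varepsilon)$ times this bound. So it holds by induction on $l$, starting from Step 2.

*Step 4: the remaining region.* Choose a homogeneous cutoff $\chi''$ supported in $\{\rho=s\}$, equal to one near the closure of $\{\chi'\ne1\}$, with $d\chi''$ supported in $\{\rho_1=s\}$. The function $\chi''\partial^\alpha S^iu$ is the advanced solution with source
$$\chi''\partial^\alpha(S+2)^iF+[\Box,\chi'']\partial^\alpha S^iu.$$
This is clear if $F$ is cut off at large $s$, and follows in general by dominated convergence. Step 3 bounds the commutator. Now (4.1), with $\gamma$ increased by $|\alpha|$, bounds $s^{|\alpha|}\chi''\partial^\alpha S^iu$ pointwise for all $i,\alpha$. Since $L\partial=s\partial/j$, property 2 gives the Hölder norms. ∎

### 4.3 A parametrix

The main linear part of $\mathcal F$ is
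$$\mathcal LU=\Box u+\sum_a\chi_a\Big((P_a(0)-\Delta)(u-C_a)+\nu_a\cdot\mathsf F_a\Big),$$
where $\Box$ is again the flat operator in $X$.

**Proposition 4.2.** *Let $\theta$ be small. There are linear maps $\mathcal G_j:f\mapsto(u,C_a,\nu_a)$ such that $[f]_{j,e\ell^{-3/2},N}\le1$ implies*
$$\begin{gathered}u\preceq es^{1/2},\qquad\partial u\preceq e\ell^{-1/2},\qquad\partial^2u\preceq e\ell^{-3/2},\\ u-C_a\preceq er^{1/2},\qquad\partial_\tau u\preceq eL^{-1/2},\qquad\partial_\tau\partial u\preceq eL^{-1}\ell^{-1/2}\quad\text{on }\operatorname{supp}\chi_a,\\ C_a\preceq es^{1/2},\quad C_a'\preceq eL^{-1/2},\quad C_a''\preceq eL^{-3/2},\quad\nu_a\preceq e,\quad\nu_a'\preceq eL^{-1},\end{gathered} \tag{4.4}$$
*and $\mathcal L\mathcal G_jf-f\preceq eL^{-1/2}\ell^{-3/2}$.*

*Proof.* *Near zone.* On each slice solve
$$P_a(0)w_a+\nu_a\cdot\mathsf F_a=\chi_{a,j}f$$
by Lemma 3.1. A homogeneous solution with $\nu=0$ that vanishes on the core is zero, by uniqueness for ODEs. So we can make the solution unique by finitely many linear conditions on $\nu$ and on point values of $w$ in the core. These conditions commute with $S$.

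Conjugating this invertible problem by the flow of $\beta\partial_r$ gives a holomorphic family of invertible problems. Differentiating the family gives
$$S^i(w_a,\nu_a)=\sum_l\binom il\mathcal B_l\,\chi_{a,j}S^{i-l}f,\qquad\|\mathcal B_l\|\le C^{l+1}l!.$$
On $\operatorname{supp}\chi_{a,j}$ we have $\ell\sim r$. Hence $\nu_a\preceq e$, and $\partial_y^\kappa w_a\preceq er^{1/2-\kappa}$ there for $\kappa\le2$.

The derivative $\partial_\tau=s^{-1}(S-\beta\partial_r)$ costs $L^{-1}$. So $u_1=\sum_a\chi_{a,j}w_a$ satisfies (4.4) with $C_a=0$. The remainder is
$$F:=f-\mathcal L(u_1,0,\nu)=\Big(1-\sum_a\chi_{a,j}^2\Big)f+\sum_a\Big(\partial_\tau^2(\chi_{a,j}w_a)-[P_a(0),\chi_{a,j}]w_a-(\chi_a-\chi_{a,j})\nu_a\cdot\mathsf F_a\Big).$$
The term with $\partial_\tau^2$ is $\preceq eL^{-2}r^{1/2}$ and is supported in $r\lesssim L$. The other terms are supported in $r\gtrsim L$. So $F\preceq eL^{-3/2}$.

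*Far zone.* Since $\tilde r\partial_{\tilde r}=\beta\partial_r$, the restriction of $F$ to $\{r>R\}$ satisfies the hypothesis of Lemma 4.1. Let $u_2$ be the solution given there, and let $C_a(\tau)$ be its value on line $a$. Extend $u_2$ to the core by $C_a$.

As $r\to R$, the function $\tilde r$ vanishes to infinite order, while $1/\beta$ grows like a power. So the extension is regular, and in the coordinates $X$
$$\partial u_2\preceq eL^{-1/2},\qquad\partial^2u_2\preceq eL^{-1/2}\ell^{-1},\qquad u_2-C_a\preceq eL^{-1/2}\ell\quad\text{on }\operatorname{supp}\chi_a.$$
Again $\partial_\tau$ costs $L^{-1}$. Thus $\mathcal G_jf=(u_1+u_2,C_a,\nu_a)$ satisfies (4.4).

The error is $(\Box u_2-F)+\sum_a\chi_a(P_a(0)-\Delta)(u_2-C_a)$. For $r\ge R+1$, the wave operators in $X$ and $\tilde X$ differ by $O(r^{-1})\partial^2+O(r^{-2})\partial$, so the error is $\preceq eL^{-1/2}\ell^{-1}r^{-1}$. For $r\le R+1$, each term is separately $\preceq eL^{-1/2}$. ∎

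## 5 Nonlinear part: exponential accuracy

### 5.1 Iteration

Fix the final value of $d$ in Proposition 4.2. Let $\mathcal O(\omega)$ be the space of formal series $f=\sum_{j\ge0}\lambda^jf_j$ with norm
$$[f_0]_{0,\omega}+\sum_{j\ge1}\Lambda^{-j}j!^{-\delta}\,[f_j]_{j,\omega,2dj}.$$
We use only weights made of powers of $s,r$ and nonpositive powers of $L,\ell$. Such weights are nondecreasing in $j$. By property 1, $\mathcal O(\omega)\mathcal O(\omega')\subset\mathcal O(\omega\omega')$, with a constant independent of $\Lambda\ge1$.

Let $U$ be a series without grade zero term, normed by the quantities (4.4) in the corresponding spaces $\mathcal O(\cdot)$. Recover $v,\mu$ from $\nu$ by integrating from infinity. Recover $\xi_j$ in the same way for $j\ge2$, and put $\xi_1=\xi^*+\int_K^\tau v_1$ with a constant $\xi^*$. Then
$$\pi\in\mathcal O(es),\qquad\pi'\in\mathcal O(e),\qquad\pi''\in\mathcal O(e/L),\qquad\xi\in\mathcal O(s^{1/4}).$$
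The constant $\xi^*$ contributes $O(1/\Lambda)$ to the last norm.

**Lemma 5.1.** *Let $K$ be large. On a small ball independent of large $\Lambda$, the map $U\mapsto\mathcal F(U)-\mathcal LU$ is bounded and Lipschitz with values in $\mathcal O(eL^{-\delta}\ell^{-3/2})$, uniformly in $\Lambda$.*

*Proof.* From (2.3), $\partial\Phi-1\in\mathcal O(s^{-3/4})$ and $\partial^2\Phi\in\mathcal O(s^{-3/4}\ell^{-1})$. Where $\chi_a=1$,
$$\pi,H,\mathring H\in\mathcal O(s^{-3/4}),\qquad\mathring H\in\mathcal O(s^{-3/2}r^{1/2}),\qquad\partial^\kappa H\in\mathcal O(s^{-3/2}\ell^{1/2-\kappa})\quad(\kappa=1,2).$$
The quantities $\pi,H,\mathring H,\partial\Phi-1$ are small in the Banach algebra $\mathcal O(1)$. So the analytic functions of them that occur in $\mathcal F$ are given by convergent power series.

Expand $\mathcal F$ around $g_a$, using (2.4). Every term that is at least quadratic lies in $\mathcal O(s^{-9/4}\ell^{-3/2})$. This is acceptable, since $s^{-2}\le eL^{-\delta}$.

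The linear terms in $U$ that are not in $\mathcal LU$ are
$$O(r^{-1})\partial_\tau\partial u,\qquad O(r^{-2})\partial_\tau u,\qquad O(r^{-2})C',\qquad O(r^{-1})\pi''. \tag{5.1}$$
By (4.4) they lie in $\mathcal O(eL^{-1/2}\ell^{-3/2})$.

The linear terms in the other black holes are $\Box k_b$ and terms of size $O(s^{-2}r^{-2})$. Since $\mathcal R(g_b)=0$, we have $\Box k_b=O(s^{-4})$. All these terms have grade zero and are acceptable.

In the region $r\gtrsim s$, the whole of $g-\eta$ obeys the bounds stated for $H$. So $\mathcal F=\Box g$ modulo $\mathcal O(s^{-9/4}\ell^{-3/2})$. There $\Box k_a=O(s^{-4})$ and $\Box(\chi_a(\mathbf k_a-k_a))\in\mathcal O(es^{-1}L^{-1})$. The sum in the definition of $\mathcal L$ lies in $\mathcal O(es^{-1/2}\ell^{-3/2})$. These terms are acceptable too. ∎

**Proposition 5.2.** *There is $U$, holomorphic in a sector, with $\mathcal F(U)=O(e^{-c\operatorname{Re}s})$ in $\mathcal C^q$. It satisfies (1.3) and, for $1\le|\alpha|\le q+2$,*
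$$|u|\lesssim|s|^{-3/2},\qquad|\partial^\alpha u|\lesssim|s|^{-2}r^{1/2-|\alpha|},\qquad|\pi^{(i)}|\lesssim|\tau|^{-1-i}, \tag{5.2}$$
*with the corresponding Hölder bounds. On $\operatorname{supp}\chi_a$ also $|u-C_a|\lesssim|s|^{-2}r^{1/2}$.*

*Proof.* *Step 1: a formal solution.* Let $\mathcal Y$ be the space of series $\sum_{j\ge1}\lambda^jf_j$, normed like $\mathcal O(e\ell^{-3/2})$ but with index $2dj-d$. Let $\mathcal G$ act on grade $j$ by $\mathcal G_j$.

Since $L^{-\delta}j!^\delta\le s^{-\delta}(j+1)!^\delta$, multiplication by $\lambda$ maps $\mathcal O(eL^{-\delta}\ell^{-3/2})$ to $\mathcal Y$ with norm $O(1/\Lambda)$. By Proposition 4.2 and Lemma 5.1, the contraction principle solves
$$f+\lambda\big(\mathcal F(\mathcal Gf)-f\big)=0 \tag{5.3}$$
in a small ball of $\mathcal Y$ when $\Lambda$ is large. Put $U_j=\mathcal G_jf_j$.

The first term is $f_1=-\mathcal F(0)$, which does not depend on $\xi^*$ or $\Lambda$. Taylor expand the $k_b$ at line $a$ in the proof of Lemma 5.1. This gives
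$$\chi_{a,1}f_1=\tau^{-2}f^0(y)+O(\tau^{-9/4})\quad\text{in }\mathcal X^q_{-3/2},\qquad f^0=O(r^{-2}).$$
So $\nu_1=\nu^0\tau^{-2}+O(\tau^{-9/4})$. We choose $\xi^*$ so that $\xi_1=\mathbf c\log\tau+\mathbf b+O(\tau^{-1/4})$.

*Step 2: truncation.* Taylor's series along $S$ extends $U_j$ holomorphically to $|\arg s|\le\theta/2$, $|s|\ge Kj$. Its bounds are multiplied by at most $2^{2dj}$. So $U_j$ obeys the bounds in the statement with an extra factor $C^j(j/|s|)^{\delta(j-1)}$.

Take $K'$ large and $|s|\ge K'J$. Truncate $f$ at grade $J$, and let $\lambda$ be a complex number with $|\lambda|\le2$. The truncated $U$ is then small. So the left side of (5.3) is holomorphic in $\lambda$ and bounded in $\mathcal C^q$, uniformly in $J$. It vanishes to order $J+1$ at $\lambda=0$. The Schwarz lemma at $\lambda=1$ gives
$$\mathcal F(U_1+\dots+U_J)=O(2^{-J}).$$

*Step 3: summation.* Let $\psi_0$ be smooth, zero on $(-\infty,0]$ and one on $[1,\infty)$. Put $U^\flat=\sum_j\psi_0(\operatorname{Re}s-K'j)\,U_j$. Near each $s$, this is exponentially close to a partial sum with $J\sim|s|$. Also $\bar\partial_sU^\flat$ and its $s$-derivatives are $O(e^{-2c\operatorname{Re}s})$. Integrating over a slightly smaller sector, set
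$$U(s)=U^\flat(s)-\frac{e^{-cs}}\pi\int\frac{e^{cs'}\,\bar\partial U^\flat(s')}{s-s'}\,d^2s'.$$
This is holomorphic. It is exponentially close to $U^\flat$, because the norms on different slices are polynomially equivalent. All the claims follow. ∎

### 5.2 The gauge condition

An energy estimate alone does not show that $\Upsilon$ is small, because of the flux through the horizons. That flux is quadratic in the time frequency, and we use analyticity to absorb it.

**Proposition 5.3.** *For this solution, $\Upsilon=O(e^{-c\operatorname{Re}s})$ in $\mathcal C^q$, in a sector.*

*Proof.* *Step 1: polynomial decay.* Argue as for (2.4). The terms of $\Upsilon$ without a derivative on $H$ are $O(r^{-2})\mathring H+O(r^{-1})\pi'$. The flat linearisation of $\Upsilon$ applied to $k_b$ is $O(r_b^{-3})$. So (5.2) gives
$$|\partial^\alpha\Upsilon|\lesssim|s|^{-2}r^{-1/2-|\alpha|},\qquad|\alpha|\le q+1. \tag{5.4}$$
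By (2.2), $\Box_G\Upsilon=O(s^{-2})\partial\Upsilon+O(e^{-cs})$.

In the coordinates $X$ we have $|G-\eta|+r|\partial G|\lesssim r^{-1}+s^{-1}\log s$. Where $\chi_a=1$, we also have $G-g_a=O(s^{-1})$ and $\partial_\tau G=O(s^{-2})$.

*Step 2: a multiplier.* Let $\mathbb T$ be the sum of the energy momentum tensors of the $\Upsilon_\lambda$. Take $R_*$ large. Let $b(r)$ increase from $0$ at $R_*$ to $1$ at $R_*^2$, with $rb'=O(1/\log R_*)$. Put
$$Y=\sigma^{5/2}\Big(X\cdot\partial_X-\sum_a(1-b(r_a))\,y_a\cdot\partial_{y_a}\Big)+\epsilon_1\Big(1-\sum_a\chi_a\Big)s^{7/2}\partial_t.$$

In flat space, and up to small relative errors, the first term contributes
$$\sigma^{5/2}\Big(\tfrac{7-6b}4|\partial_\sigma\Upsilon|^2+\tfrac{7+2b}4|\nabla\Upsilon|^2\Big)$$
to $-\mathbb T^{\mu\nu}\nabla_\mu Y_\nu$. Here $\nabla\Upsilon$ is the gradient along $\{\sigma=\text{const}\}$. This expression is positive definite for $0\le b\le1$. The second term is positive except for its cutoff errors, which the first absorbs when $\epsilon_1$ is small.

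Fix $r_1>M$ in $\mathbb D$. By Step 1, for large $s$,
$$-\mathbb T^{\mu\nu}\nabla_\mu Y_\nu\gtrsim s^{5/2}|\partial\Upsilon|^2,\qquad-\mathbb T(Y,\nabla s)\gtrsim s^{7/2}|\partial\Upsilon|^2\qquad\text{outside the tubes }r<r_1.$$
For $M\le r\le r_1$, these expressions are at least $-Cs^{-1}$ times the same right sides, since $\partial_\tau$ is causal there for $g_a$.

Let $\mathfrak e(s)$ be the integral of $|\partial\Upsilon|^2$ over the part of the slice outside the tubes $r<r_1$. Let $\mathfrak m_i(s)$ be the squared $H^1$ norm of $\partial_s^i\Upsilon$ on the cores, taken along $\Gamma\times S^2$. By Cauchy's formula, $\mathfrak m_0+\mathfrak m_1$ controls $\partial\Upsilon$ on the spheres $M\le r\le r_1$.

Take $\epsilon$ small and $B$ large, and put
$$\varpi=(s^{5/2}+Bs^{3/2})e^{-B/s}.$$
Below, all integrals run over $s\ge\sqrt B/\epsilon$. We write $\mathrm{Err}$ for $O(e^{-c\sqrt B})$, with constants depending on $\epsilon$.

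Apply the divergence theorem to $e^{-B/s}\mathbb T(Y,\cdot)$ outside the tubes $r<M$. The flux at infinity vanishes by (5.4). The flux through $t=0$ has the good sign, and the flux at $s=\sqrt B/\epsilon$ is $\mathrm{Err}$. The flux density at $r=M$ is $O(s^{7/2}e^{-B/s}(\mathfrak m_1+s^{-2}\mathfrak m_0))$. Thus
$$\int\varpi\mathfrak e\lesssim\int s^{7/2}e^{-B/s}\mathfrak m_1+\int s^{-1}\varpi(\mathfrak m_0+\mathfrak m_1)+\mathrm{Err}. \tag{5.5}$$

*Step 3: the cores.* The operator $\Box_a(0)$ is elliptic on $\Gamma\times S^2$, and injective on functions supported in the core. So it is bounded below from $H^2$ to $L^2$ on such functions. Apply this to $\Upsilon$, cut off in the real shell $2M\le r\le R$. We find that $\mathfrak m_0$ is bounded by $\mathfrak m_1+\mathfrak m_2+O(e^{-cs})$ and the squared $H^1$ norm on the shell.

To bound the $L^2$ norm on the shell, use Hardy's inequality on the surfaces $\tau=\tau_0+(r-R)_+/c_0$. Since $\varpi$ is increasing, we obtain
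$$\int\varpi\mathfrak m_0\lesssim\int\varpi(\mathfrak e+\mathfrak m_1+\mathfrak m_2)+\mathrm{Err}. \tag{5.6}$$

*Step 4: time frequencies.* We claim that for fixed $\kappa\le\frac32$ and $i=1,2$,
$$\int s^{\kappa+2i}e^{-B/s}\mathfrak m_i\lesssim(\epsilon^2B)^i\int s^\kappa e^{-B/s}\mathfrak m_0+\mathrm{Err}. \tag{5.7}$$

Regard $s^{(\kappa+1)/2}e^{-B/2s}\Upsilon$, restricted to the cores, as a function of $\log s$. It is holomorphic in a half-strip. By (5.4) it decays exponentially there, uniformly in $B$. Near the left end it is $O(e^{-cB})$, and we cut it off there.

Shifting the contour shows that its Fourier transform is $O(e^{-c|\zeta|}+e^{-cB}\langle\zeta\rangle^{-10})$. So frequencies above $\epsilon\sqrt B$ contribute $\mathrm{Err}$. So does the range $s\le\sqrt B/\epsilon$. On the remaining range, a derivative of the weight costs $B/s\le\epsilon\sqrt B$. Plancherel's theorem gives (5.7).

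*Step 5: conclusion.* By (5.7), all terms with $\mathfrak m_1$ or $\mathfrak m_2$ in (5.5) and (5.6) are at most $C\epsilon^2\int\varpi\mathfrak m_0+\mathrm{Err}$. For small $\epsilon$ and large $B$ we conclude that $\int\varpi(\mathfrak e+\mathfrak m_0)=\mathrm{Err}$.

Look near $s_0=C\sqrt B$ with $C$ large. Since $B$ is arbitrary,
$$\int_{s_0}^{s_0+1}(\mathfrak e+\mathfrak m_0)\lesssim e^{-cs_0}$$
for all large $s_0$. Interpolation with (5.4) and integration along $S$ give the claim for real $s$. The two-constants theorem, applied on dyadic pieces, extends it to a smaller sector. ∎

## 6 Overcoming the blueshift

The aim of this section is the following improvement.

**Proposition 6.1** (Arbitrary exponential rate). *There is $c>0$ such that for every $A$ there is a metric $G_A=G+O(e^{-cs})$, defined for large $s$, with*
$$\operatorname{Ric}(G_A)=O\big(e^{-\max(cs,\,A\sigma)}\big).$$
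*The two bounds hold with $q+2$ and $q-1$ derivatives respectively.*

### 6.1 Model operators

Let $\mathcal Z$ be the set of $(\varphi,z)$ with $|\varphi|\le\vartheta$, $\operatorname{Re}z>0$ and $\operatorname{Re}(ze^{i\varphi})>0$. Consider $\Box_a(z)$ and $P_a(z)$ as maps $\mathcal C^{l+2}\to\mathcal C^l$ on $\Gamma_\varphi\times S^2$, for $l\le q$.

**Lemma 6.1.** *(a) $\Box_a(z)$ is invertible for all $(\varphi,z)\in\mathcal Z$.*

*(b) There is a discrete set $\mathcal P\subset\{\operatorname{Re}z>0\}$ such that $P_a(z)$ is invertible for all $(\varphi,z)\in\mathcal Z$ with $z\notin\mathcal P$.*

*Proof.* Both operators are elliptic. At infinity they tend to $e^{-2i\varphi}\Delta-z^2$, which is invertible. So they have closed range and finite-dimensional kernel. Their indices are constant on $\mathcal Z$, and $P_a(z)$ is a compact perturbation of $\Box_a(z)$ acting on each component.

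A kernel element has finitely many harmonics. It therefore solves a system of ODEs with an irregular singular point at infinity, where the exponential factors are $e^{\pm zr}$. It is bounded on $\Gamma_\varphi$ exactly when it is recessive in $\operatorname{Re}(zr)>0$. So the dimension of the kernel does not depend on $\varphi$ or $l$.

(a) Write a mode as $e^{-z\mathsf v}w(\mathfrak r)$ times a harmonic of degree $k$. With $D=\mathfrak r(\mathfrak r-2M)$, the equation is
$$(Dw')'-2z\mathfrak r^2w'-2z\mathfrak rw-k(k+1)w=0.$$
The formal solutions at infinity begin with $\mathfrak r^{-1}$ and $e^{2z\mathfrak r}\mathfrak r^{4Mz-1}$. A kernel element is of the first kind. Its expansion in integer powers of $1/\mathfrak r$ holds for $|\arg(z\mathfrak r)|<3\pi/2$ [O, Chapter 7, §2].

As $w$ is holomorphic at $2M$, it continues to $\mathbb C\setminus(-\infty,0]$. Let $w_\Delta$ be its jump across the negative axis. The two boundary values have the same expansion, so $w_\Delta$ is of the second kind as $\mathfrak r\to-\infty$. The exponents at $\mathfrak r=0$ are $0,0$. So $w_\Delta$ is $2\pi i$ times the coefficient of $\log\mathfrak r$ in $w$, and it is regular at $0$.

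Put $\phi=e^{-z\mathfrak r}(2M-\mathfrak r)^{-2Mz}w_\Delta$. This decays exponentially at $-\infty$, is regular at $0$, and solves
$$(D\phi')'=\big(z^2\mathfrak r^4/D+k(k+1)\big)\phi.$$
On the negative axis $D>0$. Multiplying by $\bar\phi$ and integrating gives
$$\int_{-\infty}^0\Big(D|\phi'|^2+k(k+1)|\phi|^2\Big)+z^2\int_{-\infty}^0\frac{\mathfrak r^4}D|\phi|^2=0.$$
Since $z^2\notin(-\infty,0]$, we get $\phi=0$. So $w$ is entire and tends to zero at infinity. Hence $w=0$, and $\Box_a(z)$ is injective.

Suppose next that $4Mz$ is not an integer. A compactly supported source with one harmonic then has a solution holomorphic in the lens. Subtracting a multiple of the regular homogeneous solution removes its growing part. Approximation gives surjectivity, as in Lemma 3.1. So the index is zero, which proves (a).

(b) By the analytic Fredholm theorem it suffices to show that $P_a(z)$ is onto for $\varphi=0$ and one small $z>0$.

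Repeat the construction of Proposition 4.2 for a single black hole, with $\chi_a=1$, $e=1$, $L=1/z$ and $\partial_\tau$ replaced by $-z$. Use the cutoff $\chi(\tilde r/L)$, and use $(\Delta-z^2)^{-1}$ in place of Lemma 4.1. It obeys the same bounds, by scaling and Schauder estimates.

Given $f=O(\ell^{-3/2})$, we obtain $(u,C,\nu)$. By (5.1), the linearisation of $\mathcal F$ in the direction $e^{-z\tau}(u,C,\nu)$ equals $e^{-z\tau}(f+O(L^{-1/2}\ell^{-3/2}))$. For small $z$ a Neumann series removes the error. This linearisation is $P_a$ applied to $e^{-z\tau}(u+O(1/r))$, and $u$ is bounded. So $P_a(z)$ is onto. ∎

We now pass to all the black holes together. For small $\epsilon$ let $\mathcal W_\epsilon=\{\sigma\ge\epsilon s\}$, and let $\varsigma$ be either $s$ or $\sigma$. Identify the level sets of $\varsigma$ in $\mathcal W_\epsilon$ by the flow of $S$. As $\sigma/s$ is invariant under $S$, holomorphy in $s$ and in $\sigma$ are equivalent.

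Let $\mathbf P$ be either the linearisation of $\mathcal F$ in $u$, or the linear operator on the left of (2.2). We evaluate it at the solution of Proposition 5.2, or at an exponentially small holomorphic perturbation of it. Write
$$\mathbf P=\mathbf P_0(\varsigma)+\mathbf P_1(\varsigma)\partial_\varsigma+\mathbf P_2(\varsigma)\partial_\varsigma^2,\qquad\mathbf P(\varsigma,z)=\mathbf P_0-z\mathbf P_1+z^2\mathbf P_2,$$
and impose Dirichlet conditions on $\partial\mathcal W_\epsilon$. From now on $\mathcal P$ is the union of the exceptional sets of all the black holes.

**Lemma 6.2.** *Let $(\arg\varsigma,z)$ range over a compact subset of $\mathcal Z$. For the first operator assume that this set avoids $\mathcal P$. Then for large $|\varsigma|$, the operator $\mathbf P(\varsigma,z):\mathcal C^{l+2}\to\mathcal C^l$ has a uniformly bounded inverse, holomorphic in $(\varsigma,z)$. The first two $\varsigma$-derivatives of the inverse are $O(1/|\varsigma|)$.*

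*Proof.* Let $\varphi=\arg\varsigma$. As $|\varsigma|\to\infty$, the coefficients converge at bounded distance from a line to those of Lemma 6.1.

Far from the lines they are close to constants on large balls. In the rest frame $(t',y')$ of $S$ at such a point, $d\varsigma=\kappa(dt'+\mathbf e\cdot dy')$ with $\kappa>0$ and $|\mathbf e|<1$. Put $z'=\kappa ze^{i\varphi}$. The limiting operator is
$$e^{-2i\varphi}\,e^{z'\mathbf e\cdot y'}(\Delta-z'^2)\,e^{-z'\mathbf e\cdot y'}.$$
Its Green's function is a multiple of $e^{z'(\mathbf e\cdot y'-|y'|)}/|y'|$, which decays exponentially. The boundary is invariant under $S$, so in the limit it is a plane at rest. Reflection gives a Dirichlet Green's function with the same decay.

Thus all the limiting problems are uniformly invertible. Patch their inverses with a slowly varying partition of unity. This gives left and right inverses up to small errors, so $\mathbf P(\varsigma,z)$ is invertible.

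The inverse of a holomorphic family is holomorphic. Cauchy's estimate in a slightly larger sector gives $\partial_\varsigma^i\mathbf P=O(|\varsigma|^{-i})$, and the last claim follows. ∎

### 6.2 Solving at bounded frequencies

Let $\mathcal S=\{|\arg(s-T)|\le\vartheta\}$. Orient the rays
$$l_\pm=T+e^{\pm i\vartheta}\mathbb R_+,\qquad\gamma_\pm=e^{\pm i(\pi/2-\vartheta)}\mathbb R_+$$
outwards. For $s\in\mathcal S$, $s'\in l_\pm$ and $\zeta\in\gamma_\pm$, the number $\operatorname{Re}\zeta(s-s')$ equals $|\zeta|$ times the distance from $s$ to the line containing $l_\pm$.

Let $\mathcal H^l$ be the space of holomorphic $\mathcal C^l$-valued functions on $\mathcal S$, continuous up to the boundary, with norm $\sup|s|^{N_0}\|f(s)\|$. We take $N_0$ large compared with the exponent in Section 2.3. For an operator-valued symbol $\mathsf a$ define
$$\operatorname{Op}(\mathsf a)f(s)=\sum_\pm\frac{\pm1}{2\pi i}\int_{l_\pm}\int_{\gamma_\pm}\mathsf a(s,\zeta)\,e^{-\zeta(s-s')}\,d\zeta\ f(s')\,ds'.$$
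Cauchy's formula says that $\operatorname{Op}(1)$ is the identity in the interior of $\mathcal S$.

**Lemma 6.3.** *Let $\mathsf a(s,\zeta):\mathcal C^l\to\mathcal C^{l'}$ be holomorphic in $s$ and supported in $|\zeta|\le2\Omega$. Let it be smooth in $\zeta$ with uniform bounds, and holomorphic near $\zeta=0$. Then $\operatorname{Op}(\mathsf a):\mathcal H^l\to\mathcal H^{l'}$ is bounded, uniformly in $T$.*

*For $\chi_\Omega=\chi(|\zeta|/\Omega)$ and $\operatorname{dist}(s,\partial\mathcal S)\ge1$,*
$$\|(f-\operatorname{Op}(\chi_\Omega)f)(s)\|\lesssim|s|^Ce^{-\Omega\operatorname{dist}(s,\partial\mathcal S)}\|f\|_{\mathcal H^l}. \tag{6.1}$$

*Proof.* Put $D=s+1-s'$, so that $|D|\gtrsim\langle s-s'\rangle$. Repeated integration by parts gives
$$\int_{\gamma_\pm}\mathsf a\,e^{-\zeta(s-s')}d\zeta=\sum_{i<I}\partial_\zeta^i(e^\zeta\mathsf a)(s,0)\,D^{-i-1}+O(|D|^{-I}).$$
The coefficients are the same for both signs. By Cauchy's formula, the sum therefore produces bounded multiples of $f^{(i)}(s+1)$. Cauchy's estimate controls these, because $s+1$ has distance at least $\sin\vartheta$ from $\partial\mathcal S$.

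The changes of weight and of norm between $s$ and $s'$ cost a fixed power of $\langle s-s'\rangle$. So the remainder is integrable when $I$ is large. For (6.1), integrate the absolute value over $|\zeta|\ge\Omega$. ∎

The next lemma will recover the gauge condition.

**Lemma 6.4.** *Let $\mathbf P$ be the operator from (2.2). Let $w$ be holomorphic in a sector, with values in $\mathcal C^q$, and vanish near $\partial\mathcal W_\epsilon$. Suppose that $w=O(e^{-c\operatorname{Re}\sigma})$, and that $\mathbf Pw=O(e^{-A\operatorname{Re}\sigma})$ in $\mathcal C^{q-2}$. Then $w=O(e^{-A'\sigma})$ for real $\sigma$ and every $A'<A$.*

*Proof.* Let $\vartheta'$ be the half-angle of the sector. Write $\sigma=\sigma_1+i\sigma_2$, and put
$$\Psi_\gamma=\gamma\sigma_1-K_1\sigma_2^2/\sigma_1,\qquad K_1\tan^2(\vartheta'/2)=A.$$
Let $\gamma\ge c$ be the supremum of the rates for which $\|w\|e^{\Psi_\gamma}$ is bounded. Suppose that $\gamma<A$. Then $\Theta=\log\|w\|+\Psi_\gamma$ satisfies $\limsup\Theta/|\sigma|=0$.

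For every $k$ there is a point $\sigma^k$ with
$$|\sigma^k|\ge k^2,\qquad\Theta(\sigma^k)=o(|\sigma^k|),\qquad\Theta\le\Theta(\sigma^k)+1\ \text{ on }\ |\sigma-\sigma^k|\le k.$$
To find it, start at a distant point $\sigma'$ where $|\Theta|=o(|\sigma'|)$. Whenever the last condition fails, move by at most $k$ so that $\Theta$ increases by one. This stops after $o(|\sigma'|)$ moves.

Since $w=O(e^{-c\sigma_1})$, we have $\Psi_\gamma(\sigma^k)\ge c\sigma^k_1/2$. In particular $|\arg\sigma^k|\le\vartheta'/2$. Put $z_k=(\partial_1-i\partial_2)\Psi_\gamma(\sigma^k)$. These numbers are bounded, and
$$\operatorname{Re}z_k\ge\gamma,\qquad\operatorname{Re}(z_k\sigma^k)=\Psi_\gamma(\sigma^k)\ge c\sigma_1^k/2.$$
So $(\arg\sigma^k,z_k)$ stays in a compact subset of $\mathcal Z$.

The Hessian of $\Psi_\gamma$ is $O(1/|\sigma|)$. Hence
$$w_k(\zeta)=e^{z_k\zeta}\,w(\sigma^k+\zeta)/\|w(\sigma^k)\|$$
is uniformly bounded on $|\zeta|\le k$. By Cauchy's estimate, $w_k'(0)$ and $w_k''(0)$ tend to zero. Since $\gamma<A$, also $\|\mathbf Pw(\sigma^k)\|/\|w(\sigma^k)\|\to0$.

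Thus $\mathbf P(\sigma^k,z_k)w_k(0)\to0$, while $\|w_k(0)\|=1$. This contradicts Lemma 6.2. ∎

*Proof of Proposition 6.1.* Choose $c$ smaller than the rates in Propositions 5.2 and 5.3, and such that the rays $c+\gamma_\pm$ miss the countable set $\mathcal P$. For $\zeta\in\gamma_\pm$ and $|\varphi|\le\vartheta$,
$$\operatorname{Re}\big((c+\zeta)e^{i\varphi}\big)\ge c\cos\vartheta.$$
So $(\varphi,c+\zeta)\in\mathcal Z$.

Given a large $A$, put $\epsilon=c/(2A+2)$. Take $\Omega$ large, and then $T$ large. Let $\mathbf P$ be the linearisation of $\mathcal F$ on $\mathcal W_\epsilon$, with $\varsigma=s$. Define
$$\mathcal Qf=e^{-cs}\operatorname{Op}\big(\chi_\Omega\,\mathbf P(s,c+\zeta)^{-1}\big)f.$$
We have $\partial_s\operatorname{Op}(\mathsf a)=\operatorname{Op}(-\zeta\mathsf a+\partial_s\mathsf a)$. By Lemmas 6.2 and 6.3, the maps $e^{cs}\partial_s^i\mathcal Q:\mathcal H^q\to\mathcal H^{q+2}$ are bounded for $i\le2$, and
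$$e^{cs}\mathbf P\mathcal Q=\operatorname{Op}(\chi_\Omega)+O(1/T)\qquad\text{on }\mathcal H^q.$$

Add $\mathcal Qf$ to the component $u$ of $U$. The terms quadratic in $\mathcal Qf$ carry an extra factor $e^{-cs}$, and $e^{cs}\mathcal F(U)$ is small in $\mathcal H^q$. So for large $T$ the contraction principle solves
$$f=\operatorname{Op}(\chi_\Omega)f-e^{cs}\mathcal F(U+\mathcal Qf)$$
in the unit ball of $\mathcal H^q$. By (6.1) and the choice of $\Omega$,
$$\mathcal F(U+\mathcal Qf)=O(e^{-(A+1)\operatorname{Re}\sigma})\qquad\text{for }|\arg s|\le\vartheta/2,\ |s|\text{ large}.$$

Let $\chi^*$ be an $S$-invariant cutoff, equal to one on $\mathcal W_{2\epsilon}$ and supported in the interior of $\mathcal W_\epsilon$. Define $G_A$ by the components $g+\chi^*\mathcal Qf$. For this metric, $\mathcal R$ and $\Upsilon$ are $O(e^{-c\operatorname{Re}s})$ everywhere.

Outside $\mathcal W_{2\epsilon}$ we have $c\operatorname{Re}s\ge(A+1)\operatorname{Re}\sigma$. So $\mathcal R=O(e^{-(A+1)\operatorname{Re}\sigma})$ everywhere, and $\Upsilon$ obeys this bound outside $\mathcal W_{2\epsilon}$. By (2.2), Lemma 6.4 applies to $\chi^*\Upsilon$, and gives $\Upsilon=O(e^{-A\sigma})$. Now (2.1) gives the bound on the Ricci tensor. ∎

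## 7 Construction of the exact solution

We solve backwards from the spacelike cylinders $Z_a=\{r_a=r_{0,a}\}$ inside the black holes. On them $\sigma=s=\tau$. We first solve the constraint equations there.

**Lemma 7.1.** *One can change $G_A$ near the cylinders by $O(e^{-3A\tau/4})$ in $C^{q-3}$, so that the new metric $G_*$ satisfies the vacuum constraints on each $Z_a$ for large $\tau$.*

*Proof.* Let $\mathfrak C$ be the constraint map. Let $\mathfrak C'$ be its linearisation at the Schwarzschild data on $\mathbb R_\tau\times S^2$. Put $A_1=3A/4$. We claim that
$$\mathfrak C':e^{-A_1\tau}(H^q\times H^{q-1})\to e^{-A_1\tau}(H^{q-2}\times H^{q-2})$$
is onto.

The principal part of the adjoint sends a lapse $\mathsf N$ to $\nabla^2\mathsf N-(\Delta\mathsf N)\gamma$, where $\gamma$ is the induced metric. It sends a shift to its symmetrised gradient, up to a trace term. This symbol is injective. Take the Fourier transform in $\tau$. The adjoint is then bounded below at large frequencies, and also at bounded frequencies provided it has no kernel there.

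A kernel element would depend on $\tau$ through $e^{(A_1+i\omega)\tau}$. By Moncrief's theorem [Mo], elements of the kernel of the adjoint are exactly the data of Killing fields of the development. The Killing fields of Schwarzschild are independent of $\tau$. So there is no kernel, and the claim follows.

The data of $G_A$ tend to the Schwarzschild data, and violate the constraints by $O(e^{-A\tau})$. Let $\psi_T=\psi_0(\tau-T)$. For large $T$, a right inverse of $\mathfrak C'$ and the contraction principle solve
$$\mathfrak C'\mathfrak d=-\psi_T\big(\mathfrak C(\text{data}+\mathfrak d)-\mathfrak C'\mathfrak d\big).$$
The corrected data satisfy the constraints for $\tau\ge T+1$. Realise them by adding to $G_A$ a tangential tensor, affine in $r$ and cut off near $Z_a$. ∎

*Proof of Theorem 1.2.* We now work at real points with $r_a\ge r_{0,a}$. Let $g_*$ and $\Upsilon_*$ belong to $G_*$. Put $W=\frac12\max(cs,A\sigma)$, so that $\operatorname{Ric}(G_*)=O(e^{-3W/2})$. We solve
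$$\mathcal R(g_*+h)-\mathcal R(g_*)=2\operatorname{Ric}(G_*),\qquad h=\partial h=0\ \text{ on each }Z_a. \tag{7.1}$$

First cut off the right side to $s\le s_k$, and solve backwards with $h=0$ for $s\ge s_k$. Commute with up to $m+5$ coordinate derivatives, and use the multiplier $-e^{2W}\nabla s$. The boundary $t=0$ has a flux of the good sign. On $Z_a$, the equation determines the higher derivatives of $h$, and they are $O(e^{-3W/2})$.

The function $W$ is Lipschitz, with uniformly timelike gradient. So the weight produces a positive bulk term. It also controls undifferentiated terms, by integration along $\nabla s$.

Under the bootstrap assumption that $h$ is small, compare this bulk term with the error terms.

* In the cones around the lines, its coefficient is at least $c_1A$, with $c_1$ independent of $A$. For large $s$, the error terms have coefficients bounded by a constant $C_m$ independent of $A$. We fix $A$ with $c_1A>2C_m$.
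* Outside the cones, its coefficient is bounded below by a positive constant. The coefficients of the error terms tend to zero with $1/s$ and with the size of $h$.

So all error terms are absorbed for $s\ge T$, with $T$ independent of $k$. We obtain a uniform bound for $e^W\partial^\alpha h$ in $L^2$ of the slices, for $|\alpha|\le m+6$. Sobolev embedding closes the bootstrap. Letting $s_k\to\infty$ along a subsequence gives a solution of (7.1) with $h=O(e^{-W})$ in $C^{m+3}$.

Now let $G$ be the metric with components $g_*+h$, and put $\hat\Upsilon=\Upsilon-\Upsilon_*$. By (2.1), equation (7.1) says
$$\operatorname{Ric}(G)=-\partial_{(\mu}\hat\Upsilon_{\nu)}.$$
As in (2.2), $\Box_G\hat\Upsilon_\lambda+(\Box_G\mathsf x^\nu)\partial_\lambda\hat\Upsilon_\nu=0$. On $Z_a$ we have $\hat\Upsilon=0$, and the constraints force its normal derivative to vanish too.

Apply the same energy estimate to $\hat\Upsilon$, with the weight $e^{3W/2}$. There is no flux at infinity, since $\partial\hat\Upsilon=O(e^{-W})$. So $\hat\Upsilon=0$, and $\operatorname{Ric}(G)=0$.

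The metric differs from that of Proposition 5.2 by $O(e^{-cs/2})$, and $\Phi$ has not changed. So (2.3) and (5.2) give (1.2), and Proposition 5.2 gives (1.3). Restricting to $t\ge T$, with $T$ large, completes the proof. ∎
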